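\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\bN}{\mathbf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Conf}{Conf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

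\title{A Madsen--Weiss theorem for the moduli space of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of the moduli stack of stable curves in the limit of infinite genus, the limit being taken along the maps that attach a fixed elliptic curve at a separating node. It is the product of the infinite loop space of a nodal version of the Madsen--Tillmann spectrum and of a free infinite loop space, which has one factor for each topological type of subcurve. In finite genus we obtain the integral homology of an exhausting sequence of open substacks, in a range of degrees linear in the genus. For curves with additional marked points we prove a splitting of the suspension spectrum of the limit.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

The homology of the moduli space of smooth complex curves is well understood in degrees that are small compared with the genus. By Harer's theorem~\cite{Har85} it does not depend on the genus. By the theorem of Madsen and Weiss~\cite{MW07} it is the homology of a component of the infinite loop space of a Thom spectrum, the Madsen--Tillmann spectrum~$\MT$.\\

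For the Deligne--Mumford compactification the first statement already fails, because the number of boundary divisors grows with the genus. There is nevertheless a natural limit. Attaching a fixed curve of genus one with two marked points gives maps of stacks
$$
\oM_{1,1}\to\oM_{2,1}\to\oM_{3,1}\to\cdots,
$$
and the Madsen--Weiss problem for stable curves is to identify their homotopy colimit $\oM_\infty$.\\

Several parts of the answer were known. With rational coefficients, Pikaart~\cite{Pik95} described the cohomology of $\oM_{g,n}$ in large genus through a partition into orbifolds. Teleman~\cite{Tel12} stratified $\oM_{g,n}$ by the type of the component that carries a chosen marked point, and showed that the resulting exact sequences split rationally when this component has large genus. Integrally, Galatius and Eliashberg~\cite{GE06} extended the Madsen--Tillmann map to nodal curves and announced a Madsen--Weiss theorem for the open substack of irreducible curves. The closest result on the whole compactification is due to Ebert and Giansiracusa~\cite{EG11}. They attached a Pontryagin--Thom map to each boundary divisor and proved that these maps are surjective on homology with field coefficients in a range of degrees. This is a lower bound for the homology, and it leaves the homotopy type undetermined.\\

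In this paper we solve the problem. Our main result, Theorem~\ref{theorem:main}, is a weak homotopy equivalence
\begin{equation}\label{eq:intro}
\oM_\infty\;\simeq\;\Omega^\infty_0\bN\times Q\Bigg(\bigvee_{\substack{h\ge 0,\ k\ge 1\\ 2h-2+k>0}}(\oM_{h,k})_+\wedge_{hS_k}(\CP^\infty)^{\wedge k}\Bigg).
\end{equation}
Here $Q=\Omega^\infty\Sigma^\infty$, the symbol $\wedge_{hS_k}$ stands for based homotopy orbits, and $\bN$ is a nodal version of $\MT$. No plus construction is needed, since both sides are simply connected.\\

The factor indexed by $(h,k)$ records the connected subcurves of genus $h$ that meet the rest of the curve in $k$ points. In comparison with~\cite{EG11} we therefore use boundary strata of all codimensions, and we remember the moduli of the subcurve as well as the normal bundle. The presence of the spaces $\oM_{h,k}$ in the answer is not a defect of the method: the formula shows, for example, that the whole integral homology of every $\oM_{h,1}$ occurs, with a shift, as a direct summand in the homology of $\oM_\infty$.\\

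The difficulty in proving~\eqref{eq:intro} is that subcurves can be nested and can share nodes, so the corresponding strata do not meet transversally. We filter the moduli space by the largest weight $2h-2+k$ of a subcurve that avoids the marked point. At each step of the filtration the new strata are transversal to each other, and we show that adding them multiplies the homology type by one free infinite loop space. As in the work of B\"odigheimer and Tillmann~\cite{BT01} on decorated surfaces, it is Harer's theorem that separates the points of attachment from the rest of the curve. The argument works in finite genus and gives an explicit range for each step (Theorem~\ref{theorem:range}). For the whole stack $\oM_{g,n}$ with $g$ finite we get a direct summand of the homology (Corollary~\ref{corollary:summand}), and we make no claim about its complement.\\

The last section treats curves with additional marked points. There we determine the suspension spectrum of the limit, and hence its integral homology (Theorem~\ref{theorem:marked}).

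%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Framed stable curves and homological stability}\label{section:stability}

In this section we introduce our filtration of the moduli space and extend Harer's theorem to each of its terms.

\subsection{Conventions}\label{subsection:conventions}

Moduli spaces are regarded as orbifolds, and homology has integer coefficients unless others are indicated. Each orbifold below is a quotient $[T/H]$ of a manifold by a compact Lie group, and its homotopy type is that of the Borel construction $T\times_H EH$. The latter is an increasing union of manifolds $T\times_H E_j$, where $E_j$ is a $j$-connected Stiefel manifold. They submerse onto the orbifold with fibre $E_j$, and they are compact if the orbifold is. Tubular neighbourhoods, embeddings and Pontryagin--Thom collapses are always taken on such a manifold, with $j$ large compared with the degrees considered; see~\cite{EG11} for these constructions on stacks.

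In the same way, the homotopy colimit of a sequence of compact orbifolds is the telescope of a sequence of compact manifolds. To define a map on it, it is enough to give maps on the terms that are compatible up to homotopy. The choice of the homotopies will play no role.

We call a map \emph{$d$-acyclic} if its relative homology vanishes in degrees $\le d$. Thus it induces an isomorphism on $H_i$ for $i<d$ and a surjection on $H_d$. A composition of $d$-acyclic maps is $d$-acyclic. We will use two further criteria.

\begin{lemma}\label{lemma:fibres}
A map of fibrations over a common base is $d$-acyclic if it is $d$-acyclic on the fibres. In particular, let $P\to B$ be a principal $H$-bundle. Then a map $M\to B$ is $d$-acyclic if $M\times_B P\to P$ is.
\end{lemma}
\begin{proof}
The first statement follows from the relative Serre spectral sequence. For the second, regard $M$ and $B$ as fibrations over $BH$.
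\end{proof}

\begin{lemma}\label{lemma:strata}
Let a space $B$ be the union of open subsets $B_{\le 0}\subset B_{\le 1}\subset\cdots$. Suppose that each $B_m:=B_{\le m}\setminus B_{\le m-1}$ has a neighbourhood in $B_{\le m}$ that is a complex vector bundle over $B_m$. Let $f\colon M\to B$ be a map from a manifold, transversal to all the $B_m$, let $E\to B$ be a fibration, and let $F\colon M\to E$ be a lift of $f$. Suppose that
$$
F\colon f^{-1}(S)\to E|_S
$$
is $(d-2K)$-acyclic whenever $S$ is a component of some $B_m$ of complex codimension $K\le d/2$. Then $F$ is $d$-acyclic.
\end{lemma}
\begin{proof}
Filter $M$ and $E$ by the preimages of the $B_{\le m}$. By excision and the Thom isomorphism, the map
$$
H_i(M_{\le m},M_{\le m-1})\to H_i(E_{\le m},E_{\le m-1})
$$
is the sum over $S\subset B_m$ of the maps $H_{i-2K}(f^{-1}(S))\to H_{i-2K}(E|_S)$. It is therefore bijective for $i<d$ and surjective for $i=d$. By induction on $m$, each map $M_{\le m}\to E_{\le m}$ is $d$-acyclic, and we pass to the union.
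\end{proof}

\subsection{Satellites}\label{subsection:satellites}

A \emph{framing} at a smooth point of a curve is a ray in the tangent line. For $b\ge 1$, let $\cU_{g,b}$ be the moduli space of stable curves of genus $g$ with $b$ framed marked points that all lie on one irreducible component. We call it the \emph{main component}. In particular, $\cU_{g,1}$ is a circle bundle over $\oM_{g,1}$.

A \emph{subcurve} $D$ of a stable curve $C$ is a union of irreducible components. Its \emph{complement} is the union of the other components. Its \emph{weight} $w(D)$ is the degree on $D$ of the dualizing sheaf of $C$ twisted by the marked points. The weight is additive and, by stability, it is positive on each component. If $D$ is connected, has arithmetic genus $h$, carries no marked point and meets its complement in $k$ points, we say that it has \emph{type} $(h,k)$. Then $w(D)=2h-2+k$.

\begin{definition}
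The \emph{satellites} of a curve in $\cU_{g,b}$ are the connected components of the complement of the main component. For $c\ge 0$, let $\cU^c_{g,b}\subset\cU_{g,b}$ be the locus where all satellites have weight at most $c$. Let $\cU^{-1}_{g,b}$ be the locus of smooth curves.
\end{definition}

Thus $\cU^0_{g,b}$ is the locus of irreducible curves, and $\cU^c_{g,b}=\cU_{g,b}$ for large $c$. When some nodes are smoothed, each satellite of the new curve is a deformation of a subcurve of an old satellite, of the same weight as this subcurve. Hence $\cU^c_{g,b}$ is open.

Put
$$
\gamma_c:=\max\left(3,\frac{c+1}{2}\right),\qquad d_c(g):=\left\lfloor\frac{2g-2}{\gamma_c}\right\rfloor.
$$
For $g\ge 1$, the number $d_c(g)$ does not increase with $c$. Removing a satellite of type $(h,k)$ and weight $w\le c$ lowers the arithmetic genus by
\begin{equation}\label{eq:loss}
h+k-1=\frac{w+k}{2}\le\gamma_c\,k.
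\end{equation}
We will combine this with the following consequence of the definition, valid for integers $K\ge 0$:
\begin{equation}\label{eq:range}
2K\le d_c(g),\quad g'\ge g-\gamma_cK\qquad\Longrightarrow\qquad g'\ge 1,\quad d_c(g')\ge d_c(g)-2K.
\end{equation}

\subsection{Plumbing}\label{subsection:plumbing}

Let $A$ be a fixed smooth curve with framed points, possibly empty or disconnected. Match in pairs some of the framed points of $C\sqcup A$, where $C$ varies in $\cU_{g,b}$. Near each matched point choose a holomorphic coordinate whose differential is positive on the framing. The germs of such coordinates form a convex set, so by a partition of unity we can choose them smoothly in $C$. Let $\eps$ be a sufficiently small positive smooth function on $\cU_{g,b}$. For $0\le t\le 1$, join each matched pair, with coordinates $z$ and $z'$, by the equation
$$
zz'=t\eps,
$$
and denote the result by $\sigma_t(C)$. We assume that $\sigma_1(C)$ is always connected and stable, and that $b'\ge 1$ framed points are left. If $g'$ is its genus, we obtain a \emph{plumbing map}
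$$
\sigma_1\colon\cU_{g,b}\to\cU_{g',b'}.
$$
Plumbing a sphere with one framed point, in its standard coordinate, amounts to forgetting a marked point.

The map $\sigma_1$ changes neither the satellites nor the neighbourhoods of the old nodes. Locally it is the composition of a smooth map with a holomorphic plumbing, in which $\eps$ and the coefficients used to patch the coordinates are additional parameters. So it is smooth, and it multiplies the smoothing parameter of each old node by a nonvanishing function. In particular, it is transversal to all boundary strata, and $\sigma_1^{-1}(\cU^c_{g',b'})=\cU^c_{g,b}$.

If $b'=1$ and the components of $A$ are stable, then $\sigma_t$ is a homotopy in $\cU_{g',1}$ from the nodal gluing map $\sigma_0$ to $\sigma_1$. The normal line to the boundary that corresponds to a node is the tensor product of the tangent lines to the two branches. For a new node, the component of the velocity in this line is
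\begin{equation}\label{eq:velocity}
\left.\frac{d\sigma_t}{dt}\right|_{t=0}=\eps\,\frac{\partial}{\partial z}\otimes\frac{\partial}{\partial z'}.
\end{equation}

Take for $A$ a curve of genus one with two framed points, and match one of them. The resulting map
$$
\sigma\colon\cU_{g,1}\to\cU_{g+1,1}
$$
is called the \emph{stabilization}. The map $\oM_{g,1}\to\oM_{g+1,1}$ of the introduction lifts to $\cU_{g+1,1}$, and the composition $\cU_{g,1}\to\oM_{g,1}\to\cU_{g+1,1}$ is homotopic to $\sigma$. Therefore $\oM_\infty$ is also the homotopy colimit of the spaces $\cU_{g,1}$ along $\sigma$.

\subsection{Harer stability for nodal curves}

For a compact connected oriented surface $S$, let $\Gamma(S)$ be its mapping class group relative to the boundary. If $S$ has genus $g$ and $b$ boundary circles, then $\cU^{-1}_{g,b}$ is a classifying space of $\Gamma(S)$. Plumbing corresponds to gluing surfaces along boundary circles. We use Harer's theorem with the range of Boldsen and Randal-Williams.

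\begin{theorem}[\cite{Har85,Bol12,RW16}]\label{theorem:Harer}
Let $S\subset S'$ be compact connected oriented surfaces with nonempty boundary, and let $g$ be the genus of $S$. Then $H_i(\Gamma(S))\to H_i(\Gamma(S'))$ is an isomorphism for $3i\le 2g-2$.
\end{theorem}

\begin{proposition}\label{proposition:stability}
For $c\ge -1$, every plumbing map $\cU^c_{g,b}\to\cU^c_{g',b'}$ is $d_c(g)$-acyclic.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lemma:strata} with $E=B=\cU^c_{g',b'}$, filtered by the number of nodes. Let $S$ be the stratum of a dual graph with $K$ edges, where $2K\le d_c(g)$. Let $g_0'$ be the genus of its main vertex and put $g_0:=g_0'-(g'-g)$. By~\eqref{eq:loss} we have $g_0\ge g-\gamma_cK$, so $g_0\ge 1$ by~\eqref{eq:range}. Hence the preimage of $S$ is the nonempty stratum that has the same graph, except that the main vertex has genus $g_0$ and $b$ legs.

Let $m$ be the number of half-edges at the main vertex. Consider the principal bundle over $S$ given by an identification of the dual graph with the fixed one, together with framings at the $m$ corresponding branches. Over this bundle the plumbing becomes a map
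$$
\cU^{-1}_{g_0,b+m}\times R\to\cU^{-1}_{g_0',b'+m}\times R
$$
over $R$, where $R$ is the product of the moduli spaces of smooth curves at the other vertices. On the fibres it is a plumbing map, so it is $d_{-1}(g_0)$-acyclic by Theorem~\ref{theorem:Harer}. By~\eqref{eq:range},
$$
d_{-1}(g_0)\ge d_c(g_0)\ge d_c(g)-2K.
$$
Lemma~\ref{lemma:fibres} now gives the hypothesis of Lemma~\ref{lemma:strata}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of the Pontryagin--Thom maps}\label{section:PT}

Here we define the map that realizes~\eqref{eq:intro}. Section~\ref{subsection:configurations} recalls a model for free infinite loop spaces. Section~\ref{subsection:subcurves} constructs the maps attached to subcurves, and Section~\ref{subsection:nodal} the map attached to the universal curve.

\subsection{Immersions and labelled configurations: overview}\label{subsection:configurations}

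Let $\nu\to B$ be a Hermitian vector bundle of positive rank, which may vary from one component of $B$ to another. Let $X=D(\nu)/S(\nu)$ be its Thom space. It is simply connected. Denote by $\Conf(X)$ the space of finite subsets of $\mbR^\infty$ with labels in $X$, where a point is erased when its label is the base point. By the theorem of May and Segal~\cite{May72,Seg73}, there is a weak equivalence $\Conf(X)\to QX$. We use it to identify the two spaces.

Let $Z\to M$ be an immersion of closed manifolds, together with a bundle map from its normal bundle $\nu_Z$ to $\nu$. Embed $Z$ in $\mbR^\infty$. Extend the immersion to a local diffeomorphism of a small disc bundle $D(\nu_Z)\to M$ that is injective on each fibre. The preimages of a point of $M$ form a labelled configuration, and we get a map
$$
f\colon M\to\Conf(X).
$$
It represents the Pontryagin--Thom map of the immersion~\cite{KS78}. Its homotopy class does not depend on the choices and is natural for maps transversal to the immersion.

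Let $\Conf_m\subset\Conf(X)$ consist of the configurations with exactly $m$ labels on the zero section. The unions $\Conf_{\le m}$ are open. Pushing all the other labels radially to the base point gives
\begin{equation}\label{eq:Conf}
\Conf_m\simeq B^m\times_{S_m}ES_m.
\end{equation}
In particular, $\Conf_0$ is contractible. The configurations in which $m$ labels have strictly smaller norm than all the others form a neighbourhood of $\Conf_m$. It is an open polydisc bundle, and we identify it with the sum of the $m$ pull-backs of $\nu$.

The set $f^{-1}(\Conf_m)$ consists of the points of $M$ with exactly $m$ preimages in $Z$. Over an open subset of $M$ where the sheets of the immersion are transversal to each other, $f$ is transversal to all the $\Conf_m$. There we can use Lemma~\ref{lemma:strata}.

\subsection{Maps attached to subcurves}\label{subsection:subcurves}

Fix $h\ge 0$ and $k\ge 1$ with $2h-2+k>0$. Put
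$$
B_{h,k}:=\left(\oM_{h,k}\times BU(1)^k\right)\times_{S_k}ES_k,\qquad \nu_{h,k}:=\bigoplus_{j=1}^kT_j\otimes L_j.
$$
Here $T_j$ is the tangent line at the $j$-th marked point and $L_j$ is the universal line bundle on the $j$-th copy of $BU(1)$. Let $X_{h,k}$ be the Thom space of $\nu_{h,k}$. The substitution $L_j\mapsto T_j\otimes L_j$ is a self-equivalence of $B_{h,k}$, and the Thom space of the universal line bundle is $\CP^\infty$. Hence
$$
X_{h,k}\simeq(\oM_{h,k})_+\wedge_{hS_k}(\CP^\infty)^{\wedge k}.
$$

Let $Z_{h,k}$ be the moduli space of pairs $(C,D)$, where $C\in\cU_{g,1}$ and $D$ is a subcurve of type $(h,k)$ with connected complement $C'$. It is a circle bundle over
$$
\left[\left(\oM_{g-h-k+1,k+1}\times\oM_{h,k}\right)/S_k\right].
$$
The map $Z_{h,k}\to\cU_{g,1}$ is a proper representable immersion. The curve $D$ and the tangent lines to $C'$ at the points of $C'\cap D$ define a map $Z_{h,k}\to B_{h,k}$. The normal bundle of the immersion is the pull-back of $\nu_{h,k}$. Taking together all the types of a given weight $w\ge 1$, we obtain
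$$
f_w\colon\cU_{g,1}\to\Conf(X_w),\qquad X_w:=\bigvee_{2h-2+k=w}X_{h,k}.
$$
The stabilization is transversal to these immersions. It preserves the subcurves $D$ and the tangent lines at their nodes. Therefore
\begin{equation}\label{eq:f compatible}
f_w\circ\sigma\simeq f_w.
\end{equation}

\begin{lemma}\label{lemma:triangular}
Let $c\ge 0$ and $w=2h-2+k$. If $w>c$, then $Z_{h,k}$ is empty over $\cU^c_{g,1}$. If $w=c$, then the preimages in $Z_{h,k}$ of a curve $C\in\cU^c_{g,1}$ are its satellites of type $(h,k)$. Over $\cU^c_{g,1}$, all the sheets of the immersions of weight $c$ are transversal to each other.
\end{lemma}
\begin{proof}
A connected subcurve $D$ without the marked point is contained in a satellite $D'$. We have $w(D)\le w(D')\le c$, and the first inequality is strict unless $D=D'$. Conversely, every satellite has connected complement. This proves the first two statements. Different satellites are attached at disjoint sets of nodes, and different nodes are smoothed independently, which proves the third.
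\end{proof}

\subsection{The nodal Madsen--Tillmann spectrum}\label{subsection:nodal}

Recall that $\MT=BU(1)^{-L}$ is the Thom spectrum of the negative of the universal line bundle. For a family of smooth curves over a manifold $M$, the Pontryagin--Thom construction gives the Madsen--Tillmann map $M\to\Omega^\infty\MT$~\cite{MT01}. Combined with Theorem~\ref{theorem:Harer}, the Madsen--Weiss theorem reads as follows.

\begin{theorem}[\cite{MW07}]\label{theorem:MW}
The Madsen--Tillmann map from $\cU^{-1}_{g,1}$ to the component of $\Omega^\infty\MT$ containing its image induces an isomorphism on $H_i$ for $3i\le 2g-2$.
\end{theorem}

The idea of extending this map to nodal curves is due to Galatius and Eliashberg~\cite{GE06}. We give the construction in the form that we need.

Let $G:=U(1)\wr S_2$ act on $V=\mbC^2$ by monomial matrices, and on $\nu=\mbC$ in such a way that $q(x,y)=xy$ is equivariant. We use the same letters for the associated bundles over $BG$, and we denote the Thom space of $\nu$ by $X_0$. Over the sphere bundle $S(V)$, the differential $dq\colon V\to\nu$ is surjective. Its kernel is classified by a map $S(V)\to BU(1)$. Let $Y$ be the homotopy pushout of
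$$
D(V)\leftarrow S(V)\to BU(1).
$$
The virtual bundles $V-\nu$ on $D(V)$ and $L$ on $BU(1)$ are identified over $S(V)$, so they glue to a virtual bundle $\xi$ on $Y$.

\begin{definition}
The \emph{nodal Madsen--Tillmann spectrum} is the Thom spectrum $\bN:=Y^{-\xi}$.
\end{definition}

Collapsing $BU(1)\subset Y$ gives a cofibre sequence
\begin{equation}\label{eq:cofibre}
\MT\to\bN\stackrel{p}{\to}\Sigma^\infty X_0.
\end{equation}
Since $X_0$ is simply connected, $\pi_0\bN=\pi_0\MT$. We have $\pi_1\MT=0$, by Theorem~\ref{theorem:MW} and because mapping class groups of genus at least $3$ are perfect. Hence $\pi_1\bN=0$.

Let $\pi\colon\cC\to M$ be a family of nodal curves over a closed manifold, induced by a map transversal to the boundary strata. Then $\cC$ is a manifold. The nodes form a submanifold $\Sigma\subset\cC$, and the unordered pairs of tangent lines to the branches define a map $\Sigma\to BG$. Along $\Sigma$, the differential $d\pi$ has kernel $V$ and cokernel $\nu$. The bundle $V$ is the normal bundle of $\Sigma$ in $\cC$, and $\nu$ is the normal bundle of the immersion $\Sigma\to M$.

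Near $\Sigma$ we can split off an isomorphism from $d\pi$ and reduce it to a map $V\to\nu$. To first order in the normal direction, this map is $dq$. So on a small sphere bundle it is linearly homotopic to $dq$ through surjections. Outside $\Sigma$, the map $d\pi$ is surjective, and its kernel is the vertical tangent bundle. Together these data give a map $\cC\to Y$ and a stable isomorphism of $T\cC-\pi^*TM$ with the pull-back of $\xi$. An embedding of $\cC$ in $M\times\mbR^\infty$ then gives a Pontryagin--Thom map
$$
\beta\colon M\to\Omega^\infty\bN.
$$

\begin{lemma}\label{lemma:beta}
For the universal curve over $\cU_{g,1}$, the map $\beta$ has the following properties.
\begin{itemize}
\item[1.] The composition $p\circ\beta$ is homotopic to the map $f_0\colon\cU_{g,1}\to\Conf(X_0)$ of the immersion $\Sigma\to\cU_{g,1}$. Given a compact subset of $\cU^{-1}_{g,1}$, we can arrange that on this subset $\beta$ is the Madsen--Tillmann map and the homotopy is constant at the base point.
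\item[2.] The map $\beta\circ\sigma$ is homotopic to the translate of $\beta$ by a constant.
\end{itemize}
\end{lemma}
\begin{proof}
The map $\cC\to Y$ is transversal to the zero section of $D(V)$, and the preimage of this section is $\Sigma$. So $p\circ\beta$ is the collapse onto a tubular neighbourhood of $\Sigma$ in $M\times\mbR^\infty$. The map $f_0$ corresponds to another such neighbourhood. Both neighbourhoods, and an isotopy between them, can be taken arbitrarily close to $\Sigma$. This proves part~1.

For part 2, remove from each curve a small coordinate disc around the framed point. The boundary of the remaining family is trivialized. Embed this family in $M\times(-\infty,0]\times\mbR^\infty$, with its boundary over $0$, so that near the boundary neither the embedding nor the tangential data depend on the point of $M$. The collapse is then a family of paths in $\Omega^{\infty-1}\bN$ that go from the base point to a fixed point. We obtain $\beta$ by closing the boundary with a fixed disc, and $\beta\circ\sigma$ by closing it with a fixed one-holed torus. Each operation concatenates the family with a path that does not depend on the point of $M$. So the two results differ by a fixed loop.
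\end{proof}

Let $\beta_0$ be the translate of $\beta$ that lands in the zero component $\Omega^\infty_0\bN$. For $c\ge 0$, put
$$
W_c:=\Omega^\infty_0\bN\times\prod_{w=1}^cQX_w,\qquad \alpha^c:=(\beta_0,f_1,\ldots,f_c)\colon\cU_{g,1}\to W_c.
$$
The union $W$ of the spaces $W_c$ is weakly equivalent to the right-hand side of~\eqref{eq:intro}. For a fixed genus, $f_w$ is constant for all large $w$. By~\eqref{eq:f compatible} and part~2 of Lemma~\ref{lemma:beta}, we therefore obtain a map
$$
\alpha=(\beta_0,f_1,f_2,\ldots)\colon\oM_\infty\to W.
$$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The homotopy type of $\oM_\infty$}

We state the results in Section~\ref{subsection:results} and prove them in Section~\ref{subsection:proofs}.

\subsection{Main results}\label{subsection:results}

\begin{theorem}\label{theorem:main}
The map
$$
\alpha\colon\oM_\infty\to\Omega^\infty_0\bN\times Q\Big(\bigvee_{h,k}X_{h,k}\Big)
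$$
is a weak homotopy equivalence. The wedge is taken over $h\ge 0$ and $k\ge 1$ with $2h-2+k>0$.
\end{theorem}

This theorem is the limit of the following statement in finite genus.

\begin{theorem}\label{theorem:range}
Let $g\ge 1$ and $c\ge 0$. The map $\alpha^c\colon\cU^c_{g,1}\to W_c$ induces an isomorphism on integral homology in degrees less than
$$
d_c(g)=\left\lfloor\frac{4g-4}{\max(6,c+1)}\right\rfloor,
$$
and a surjection in degree $d_c(g)$.
\end{theorem}

The case $c=0$ is a version of the result on irreducible curves announced in~\cite{GE06}. Our proof includes this case and does not rely on the announcement.

\begin{corollary}\label{corollary:homotopy}
For $i\ge 1$ we have
$$
\pi_i(\oM_\infty)\cong\pi_i(\bN)\oplus\bigoplus_{h,k}\pi_i^s(X_{h,k}).
$$
The rational homology of $\oM_\infty$ is the free graded-commutative algebra on
$$
\bigoplus_{i\ge 1}\mbQ\,e_i\;\oplus\;\widetilde H_*(X_0,\mbQ)\;\oplus\;\bigoplus_{h,k}\left(H_*(\oM_{h,k},\mbQ)\otimes\widetilde H_*(\CP^\infty,\mbQ)^{\otimes k}\right)_{S_k},\qquad \deg e_i=2i.
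$$
\end{corollary}

\begin{corollary}\label{corollary:summand}
Let $n,c\ge 0$ and $0\le i<d_c(g-c-1)$. Then $H_i(W_c,\mbZ)$ is a direct summand of $H_i(\oM_{g,n},\mbZ)$.
\end{corollary}

\begin{remark}
The space $X_{h,k}$ is $(2k-1)$-connected. So $\pi_2(\oM_\infty)$ is the sum of $\pi_2\bN\cong\mbZ^2$ and of one copy of $\mbZ$ for each type $(h,1)$, $h\ge 1$. This agrees with the familiar divisor classes $\lambda,\delta_0,\delta_1,\delta_2,\ldots$. In general,
$$
\widetilde H_i(X_{h,1})=\bigoplus_{j\ge 1}H_{i-2j}(\oM_{h,1}),
$$
which gives the summands mentioned in the introduction.
\end{remark}

\subsection{Proof of the main results}\label{subsection:proofs}

Theorem~\ref{theorem:range} says that $\alpha^c$ is $d_c(g)$-acyclic on $\cU^c_{g,1}$. We prove this by induction on $c$. Step~1 deduces the case $c=0$ from the Madsen--Weiss theorem, and Step~2 is the induction step. In Step~3 we let $g$ and $c$ tend to infinity. The corollaries are proved in Step~4.

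\subsubsection{Step 1: irreducible curves}

Restrict the map $p\colon\Omega^\infty\bN\to QX_0\simeq\Conf(X_0)$ to the component containing the image of $\beta$, and replace it by a fibration $E\to\Conf(X_0)$. The base is simply connected, so by~\eqref{eq:cofibre} the fibre is a component of $\Omega^\infty\MT$. By part~1 of Lemma~\ref{lemma:beta}, the map $\beta$ gives a lift
$$
F\colon\cU^0_{g,1}\to E
$$
of $f_0$. We have to show that $F$ is $d_0(g)$-acyclic. The sheets of $\Sigma$ are transversal to each other, so it is enough to check the hypothesis of Lemma~\ref{lemma:strata} for the strata $\Conf_m$ with $2m\le d_0(g)$.

Let $m=0$. For the compact set in Lemma~\ref{lemma:beta} take a deformation retract of $\cU^{-1}_{g,1}$. It exists because $\cU^{-1}_{g,1}$ is the complement of a normal crossings divisor. On this set, $F$ is the Madsen--Tillmann map into the fibre over the empty configuration. Since $\Conf_0$ is contractible, Theorem~\ref{theorem:MW} shows that
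\begin{equation}\label{eq:open stratum}
F\colon\cU^{-1}_{g,1}\to E|_{\Conf_0}\quad\text{is $d_0(g)$-acyclic}.
\end{equation}

Let $m\ge 1$. Let $P\to\Conf_m$ be the principal $G\wr S_m$-bundle obtained by ordering the $m$ distinguished points and trivializing the $G$-bundle at their labels. By~\eqref{eq:Conf}, the space $P$ is weakly contractible. The set $f_0^{-1}(\Conf_m)$ consists of the irreducible curves with $m$ nodes. The pull-back of $P$ to it is the space of their framed normalizations,
$$
\Phi:=\cU^{-1}_{g-m,2m+1}.
$$
By Lemma~\ref{lemma:fibres}, it suffices to prove that the map $\Phi\to E|_P$ is $(d_0(g)-2m)$-acyclic. Here and below, a restriction sign also denotes a pull-back.

The tubular neighbourhood of $\Conf_m$ is the quotient of $P\times\mbC^m$ by $G\wr S_m$. Denote by $s_1,\ldots,s_m$ the coordinates on $\mbC^m$. Let $P^+\subset P\times\mbC^m$ be the subset where all the $s_j$ have positive real part. Its image lies in $\Conf_0$. The spaces $P$, $P\times\mbC^m$, $P^+$ and $\Conf_0$ are all weakly contractible, so we have weak equivalences
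\begin{equation}\label{eq:zigzag}
E|_P\to E|_{P\times\mbC^m}\leftarrow E|_{P^+}\to E|_{\Conf_0}.
\end{equation}

Let $\sigma_t\colon\Phi\to\cU^0_{g,1}$ be the plumbing homotopy for the $m$ pairs of branches. If the function $\eps$ is small enough, $f_0\circ\sigma_t$ stays in the tubular neighbourhood. It then lifts to a homotopy $\Phi\times[0,1]\to P\times\mbC^m$ that starts with the given map $\Phi\to P$. By~\eqref{eq:velocity}, the argument of each $s_j$ tends to $0$ as $t\to 0$, locally uniformly on $\Phi$. After shrinking $\eps$, we may therefore assume that the lift ends in $P^+$. Together with $F\circ\sigma_t$, this lift shows that the equivalences~\eqref{eq:zigzag} carry the map $\Phi\to E|_P$ to the composition
$$
\cU^{-1}_{g-m,2m+1}\stackrel{\sigma_1}{\longrightarrow}\cU^{-1}_{g,1}\stackrel{F}{\longrightarrow}E|_{\Conf_0}.
$$
The composition is $d_0(g-m)$-acyclic, by Theorem~\ref{theorem:Harer} and~\eqref{eq:open stratum}. Since $d_0(g-m)\ge d_0(g)-2m$ by~\eqref{eq:range}, the case $c=0$ is proved.

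\subsubsection{Step 2: adding the satellites of weight $c$}

Let $c\ge 1$, and suppose that Theorem~\ref{theorem:range} holds for $c-1$. We apply Lemma~\ref{lemma:strata} to the lift
$$
\alpha^c=(\alpha^{c-1},f_c)\colon\cU^c_{g,1}\to W_{c-1}\times\Conf(X_c)
$$
of the map $f_c$. The transversality that it requires is given by Lemma~\ref{lemma:triangular}.

A component $S$ of $\Conf_m$ corresponds to an unordered list $(h_1,k_1),\ldots,(h_m,k_m)$ of types of weight $c$. Its complex codimension is $K=\sum k_j$, and we assume that $2K\le d_c(g)$. By Lemma~\ref{lemma:triangular}, the set $f_c^{-1}(S)$ consists of the curves whose satellites of weight $c$ have exactly these types. Put
$$
g':=g-\sum_{j=1}^m(h_j+k_j-1),\qquad R:=\prod_{j=1}^m\oM_{h_j,k_j}.
$$
By~\eqref{eq:loss}, we have $g'\ge g-\gamma_cK$.

Let $P\to S$ be the principal bundle obtained by numbering the $m$ distinguished points according to the list, ordering the $k_j$ marked points of each label, and trivializing all the line bundles $L_i$. Then $P\simeq R$. Its pull-back to $f_c^{-1}(S)$ parameterizes the same curves, with a numbering of the satellites of weight $c$ and of their points of attachment, and with framings of the main component at these points. Removing these satellites leaves a stable curve with $K+1$ framed points on the main component, and all its satellites have weight at most $c-1$. So the pull-back is $\cU^{c-1}_{g',K+1}\times R$.

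By Lemma~\ref{lemma:fibres}, it is enough to prove that the map
$$
\cU^{c-1}_{g',K+1}\times R\to W_{c-1}\times R
$$
over $R$ is $(d_c(g)-2K)$-acyclic on the fibres. Since $R$ is connected, we may take the fibre over a collection $A=(D_1,\ldots,D_m)$ of \emph{smooth} curves. Choose framings at their marked points. On this fibre our map is $\alpha^{c-1}\circ\sigma_0$, where $\sigma_0$ attaches $A$ at $K$ nodes.

The map $\alpha^{c-1}$ is defined on the whole space $\cU_{g,1}$, and in this space $\sigma_0$ is homotopic to the plumbing map $\sigma_1$. After the plumbing, the curves $D_j$ become part of the main component. Our map is therefore homotopic to the composition
$$
\cU^{c-1}_{g',K+1}\stackrel{\sigma_1}{\longrightarrow}\cU^{c-1}_{g,1}\stackrel{\alpha^{c-1}}{\longrightarrow}W_{c-1}.
$$
By Proposition~\ref{proposition:stability} and the induction hypothesis, the composition is $d_{c-1}(g')$-acyclic. Finally,~\eqref{eq:range} gives
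$$
d_{c-1}(g')\ge d_c(g')\ge d_c(g)-2K.
$$
This completes the proof of Theorem~\ref{theorem:range}.

\subsubsection{Step 3: proof of Theorem~\ref{theorem:main}}

The stabilization preserves the filtration by $c$, so
$$
H_*(\oM_\infty)=\colim_c\,\colim_g\,H_*(\cU^c_{g,1}).
$$
For $w>c$, the map $f_w$ sends $\cU^c_{g,1}$ to the contractible set $\Conf_0$, by Lemma~\ref{lemma:triangular}. Hence the restriction of $\alpha$ to $\cU^c_{g,1}$ is homotopic to $\alpha^c$ followed by the inclusion $W_c\subset W$. For fixed $c$, the number $d_c(g)$ tends to infinity with $g$. So Theorem~\ref{theorem:range} identifies the inner colimit with $H_*(W_c)$, and $\alpha$ is an isomorphism on integral homology.

The group $\pi_1(\oM_{g,1})$ is a quotient of the mapping class group in which all Dehn twists are trivial, because they are represented by loops around the boundary divisors. Dehn twists generate the mapping class group. Hence $\oM_{g,1}$ and $\oM_\infty$ are simply connected. The space $W$ is also simply connected, because $\pi_1\bN=0$ and all the spaces $X_w$ are simply connected. By Whitehead's theorem, $\alpha$ is a weak equivalence.

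\subsubsection{Step 4: proof of the corollaries}

The first statement of Corollary~\ref{corollary:homotopy} is immediate. In positive degrees, $\pi_*\MT\otimes\mbQ$ has one generator in each even degree and none in odd degrees. The space $\widetilde H_*(X_0,\mbQ)$ is also concentrated in even degrees. So the rational homotopy sequence of~\eqref{eq:cofibre} breaks into short exact sequences. The second statement follows, because the rational homology of a connected infinite loop space is the free graded-commutative algebra on its rational homotopy.

Let us prove Corollary~\ref{corollary:summand}. The constructions of Section~\ref{section:PT} also apply to $\oM_g$ and give a map $\oM_g\to W_c$. Consider the map
$$
\rho\colon\cU^c_{g-c-1,1}\to\oM_g
$$
that stabilizes $c+1$ times and then forgets the marked point. It is transversal to the boundary. After the stabilizations, the main component has geometric genus at least $c+1$, so it is not contained in any subcurve of weight at most $c$. Therefore $\rho$ pulls back the immersions of weight at most $c$ to the immersions of Section~\ref{subsection:subcurves}. Together with part~2 of Lemma~\ref{lemma:beta}, this shows that the composition of $\rho$ with $\oM_g\to W_c$ is homotopic to $\alpha^c$.

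By Theorem~\ref{theorem:range}, this composition is an isomorphism on $H_i$. It remains to observe that $\rho$ factors through $\oM_{g,n}$. For $n\le 1$ this is clear, and for $n\ge 2$ we attach a fixed rational curve with $n$ further marked points.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Curves with marked points}

Label the marked points on the curves of $\oM_{g,n+1}$ by $0,1,\ldots,n$. Let $\oM_{\infty,n}$ be the homotopy colimit of these spaces along the maps that attach the fixed elliptic curve at the point $0$. Thus $\oM_{\infty,0}=\oM_\infty$.

For a nonempty finite set $I$, define
$$
X_I:=X_I^{\mathrm{free}}\vee\bigvee_{\substack{h\ge 0,\ k\ge 1\\ 2h-2+k+|I|>0}}(\oM_{h,k+|I|})_+\wedge_{hS_k}(\CP^\infty)^{\wedge k},
$$
where $X_I^{\mathrm{free}}$ is $\CP^\infty_+$ if $|I|=1$ and a point otherwise.

\begin{theorem}\label{theorem:marked}
There is an equivalence of spectra
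$$
\Sigma^\infty(\oM_{\infty,n})_+\;\simeq\;\Sigma^\infty(\oM_\infty)_+\wedge\bigvee_{\mathcal P}\bigwedge_{I\in\mathcal P}X_I,
$$
where $\mathcal P$ runs over the partitions of the set $\{1,\ldots,n\}$.
\end{theorem}
\begin{proof}
Let $\cV_g\to\oM_{g,n+1}$ be the circle bundle of framings at the point $0$. We call the component containing this point the main one. As in Section~\ref{subsection:plumbing}, the space $\oM_{\infty,n}$ is the homotopy colimit of the spaces $\cV_g$ along plumbing.

A \emph{pattern} $\tau$ is a partition $\mathcal P$ in which some of the one-element blocks are declared free, and every other block $I$ is given a pair $(h_I,k_I)$ as in the definition of $X_I$. Put
$$
w(\tau):=\sum_I(2h_I-2+k_I+|I|),\qquad K:=\sum_Ik_I,\qquad R_\tau:=\prod_I\oM_{h_I,k_I+|I|},
$$
where $I$ runs over the blocks that are not free. Let $b$ be the sum of $K$ and the number of free blocks. Let $B_\tau$ be the homotopy quotient of $R_\tau\times BU(1)^b$ by $\prod_IS_{k_I}$. As in Section~\ref{subsection:subcurves}, it carries a bundle $\nu_\tau$ of rank $K$, and we denote its Thom space by $X_\tau$. Then
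$$
\bigvee_{\mathcal P}\bigwedge_{I\in\mathcal P}X_I\simeq\bigvee_\tau X_\tau.
$$

Let $Z_\tau$ parameterize the curves $C\in\cV_g$ together with pairwise disjoint connected subcurves $D_I$, one for each block that is not free. We require that $D_I$ has genus $h_I$ and carries exactly the marked points of $I$. We also require that the complement $C'$ of $\bigcup D_I$ is connected and meets $D_I$ in $k_I$ points. The curve $C'$ carries the point $0$ and $b$ other special points, namely the free marked points and the points of attachment.

The curves $D_I$ and the tangent lines to $C'$ at these $b$ points give a map $Z_\tau\to B_\tau$. Stabilizing $C'$ once and then forgetting the $b$ points gives a map $Z_\tau\to\oM_\infty$. The map $Z_\tau\to\cV_g$ is a proper immersion, and its normal bundle is the pull-back of $\nu_\tau$. The Pontryagin--Thom construction thus gives a map of spectra
$$
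t_\tau\colon\Sigma^\infty(\cV_g)_+\to\Sigma^\infty(\oM_\infty)_+\wedge X_\tau.
$$
These maps commute with the stabilization up to homotopy, for the same reason as in~\eqref{eq:f compatible}. For each $g$, only finitely many of the spaces $Z_\tau$ are nonempty. So the $t_\tau$ combine to a map $t$ between the two sides of the theorem. Both spectra are connective, and it suffices to show that $t$ is an isomorphism on homology.

For $c\ge 0$, let $\cV^c_g\subset\cV_g$ be the open subset where the satellites that carry marked points have total weight at most $c$. Let $\cV^{-1}_g$ be empty, and write $H_*(\cV^c)$ for $\colim_gH_*(\cV^c_g)$. Each $D_I$ is contained in a satellite that carries marked points. So, as in Lemma~\ref{lemma:triangular}, the space $Z_\tau$ is empty over $\cV^c_g$ if $w(\tau)>c$. If $w(\tau)=c$, then over $\cV^c_g$ the $D_I$ are exactly these satellites. In this case let $Z^\circ_\tau$ be the part of $Z_\tau$ over $\cV^c_g$. It is embedded in $\cV^c_g$, and
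$$
\cV^c_g\setminus\cV^{c-1}_g=\bigsqcup_{w(\tau)=c}Z^\circ_\tau.
$$

We claim that the map $Z^\circ_\tau\to\oM_\infty\times B_\tau$ becomes an isomorphism on homology as $g\to\infty$. Indeed, after ordering the points of attachment and framing the $b$ special points, it becomes a map
$$
\cU_{g',b+1}\times R_\tau\to\oM_\infty\times R_\tau
$$
over $R_\tau$, where $g-g'$ depends only on $\tau$. On the fibres it is a plumbing map $\cU_{g',b+1}\to\cU_{g'+1,1}$, followed by the natural map to $\oM_\infty$. By Proposition~\ref{proposition:stability}, this plumbing map is an isomorphism on homology in the limit of large genus on each term of the filtration of Section~\ref{subsection:satellites}. It is therefore one on their union, and the claim follows.

By the Thom isomorphism, the maps $t_\tau$ with $w(\tau)=c$ thus induce an isomorphism
\begin{equation}\label{eq:graded}
H_*(\cV^c,\cV^{c-1})\to\bigoplus_{w(\tau)=c}\widetilde H_*\big((\oM_\infty)_+\wedge X_\tau\big).
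\end{equation}
Let us show by induction on $c$ that $t$ maps $H_*(\cV^c)$ isomorphically onto the sum of the terms with $w(\tau)\le c$. Suppose that this holds for $c-1$. Then the map $H_*(\cV^{c-1})\to H_*(\cV^c)$ is injective, so the sequence of the pair breaks into short exact sequences. The statement for $c$ now follows from~\eqref{eq:graded} and the five lemma. Taking the union over $c$ completes the proof.
\end{proof}

\end{document}
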